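\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pack}{\mathsf{Pack}}
\newcommand{\Round}{\mathsf{Round}}
\newcommand{\Reduce}{\mathsf{Reduce}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Finding Maximal Matchings in $O(\log n\log\log n)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a maximal matching of any $n$-vertex graph can be found deterministically in $O(\log n\log\log n)$ space. To our knowledge, the best previous bound was $O(\log^2 n)$, which follows from the parallel algorithm of [Luby, SICOMP 1986]. In the same space we obtain a $2$-approximate minimum vertex cover and, for every fixed $\delta>0$, a $(1-\delta)$-approximate maximum matching. The algorithm adapts the trimmed and synchronized chains that [Yang, 2026] introduced for random walks.
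\end{abstract}

\section{Introduction}

Maximal matching is a standard example of a problem that is easy for a greedy algorithm and becomes difficult when earlier choices cannot be stored. Karp and Wigderson~\cite{KW85} placed it in $\mathsf{NC}$, and Luby~\cite{Lub86} placed it in $\mathsf{NC}^2$. Simulating depth by space~\cite{Bor77} then gives a deterministic $O(\log^2 n)$-space algorithm. For general graphs we know of no better bound, even for approximating maximum matching or minimum vertex cover within a constant factor.

\begin{definition}[Maximal matching]
A matching of a graph is a set of pairwise disjoint edges. It is maximal if every edge of the graph has an endpoint covered by the matching.
\end{definition}

We solve the problem within a $\log\log n$ factor of logarithmic space. As usual, the input is read-only and the output is write-only.

\begin{theorem}\label{thm:main}
A maximal matching of a simple undirected $n$-vertex graph can be computed deterministically with
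\[
O(\log n\log\log n)
\]
bits of work space.
\end{theorem}

The running time is $n^{O(\log\log n)}$, and whether $O(\log n)$ space suffices remains open. Standard reductions give two approximation algorithms.

\begin{corollary}\label{cor:approx}
For every fixed $\delta>0$, a $(1-\delta)$-approximate maximum matching and a $2$-approximate minimum vertex cover of a general graph can be computed deterministically in $O(\log n\log\log n)$ space.
\end{corollary}

The central subroutine works on a graph of maximum degree $\Delta$. It shrinks the expected number of high-degree vertices by a factor $\Delta^{\Omega(1)}$, and it adds only $O(\log\Delta\log\log n)$ bits to the seed and to the recursion stack. It first computes an almost maximal fractional matching and then rounds it with almost no loss. Each task is solved by a chain of procedures in which two calls to one level square the error. Expander lifts and \emph{trimming} keep the degrees small inside these calls.

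The subroutine is needed at $O(\log\log n)$ degree scales. We run all scales together in a synchronized two-dimensional chain, so that they share both stack depth and random bits. The seed is then short enough to enumerate.

\subsection{Related work}

\paragraph{Matching in small space.}
Datta, Kulkarni, and Mukherjee~\cite{DKM16} gave logspace approximation schemes for maximum matching in sparse classes, including planar and bounded-degree graphs. Biswas, Raman, and Saurabh~\cite{BRS21} studied tradeoffs between space and approximation ratio for vertex cover and related problems. Kapralov et al.~\cite{KMNT20} estimate the matching size within a constant factor from random edge samples in $O(\log^2n)$ space. Theorem~\ref{thm:main} applies to all graphs and gives exact maximality.

The recently announced equality $\mathsf{L}=\mathsf{BPL}$~\cite{Ope26} concerns random bits that are read once. A low-space simulation of a randomized matching algorithm such as~\cite{II86} rereads its coins whenever it recomputes a decision, so the equality does not directly apply. We do not use it.

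\paragraph{Parallel and local algorithms.}
Ghaffari and Jiang~\cite{GJ26} find a maximal matching deterministically with linear work and polylogarithmic depth. Fischer~\cite{Fis20} obtains distributed algorithms by rounding fractional matchings. The closest precedent for our recursions is the local computation algorithm of Ghaffari and Uitto~\cite{GU19}, which splits a round-based process into halves and simulates each half on a sparser graph. That work bounds queries, whereas we must also bound the seed and the information needed to return from a query. Our rounding follows the nibble method~\cite{Rod85} and uses random vertex partitions as in~\cite{CLMMOS18}.

\paragraph{Trimming and synchronized chains.}
Yang~\cite{Yan26} approximates random walks by squaring on lifted state spaces and trimming rows that become heavy. His key idea is to let every level make partial progress in each round. A level keeps the earlier work that is still valid and withholds its unresolved rows from the next level. A recurrence then shows that the number of unstable rows decays. Section~\ref{sec:chain} transfers this scheme to matchings, with levels that run at different speeds.

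As in~\cite{Yan26}, we use one shared vertex register and short reverse labels, following Reingold~\cite{Rei08}. The lift in Section~\ref{sec:frac} is a weighted form of the zig-zag product~\cite{RVW02}. The reuse of a seed in Section~\ref{sec:round} is in the spirit of~\cite{INW94}.

\section{Preliminaries}

\subsection{Notation and Parameters}

The input is $G=(V,E)$ with $V=[n]$ and $n\ge4$. Logarithms are binary, and $\ell=\lceil\log\log n\rceil$. We write $V(M)$ for the set of vertices covered by a matching $M$. A graph has \emph{ports in $[\Delta]$} if the edges at each vertex carry distinct labels from $[\Delta]$. An \emph{arc} is an oriented edge, named by its tail and its port there.

Let $\kappa\ge8$ be an integer constant, fixed in Section~\ref{sec:exp}. For $j\ge0$ put
\[
\eta_j=2^{-12\cdot2^j},\qquad D_j=\eta_j^{-\kappa},\qquad
\eps_0=\tfrac78,\qquad \eps_{j+1}=\eps_j^2+20\eta_j .
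\]
Thus $D_{j+1}=D_j^2$ and $\log D_j=\Theta(2^j)$. Since $\eps_j\ge(7/8)^{2^j}$, we have $20\eta_j\le\eps_j^2/100$. Hence $1.01\,\eps_{j+1}\le(1.01\,\eps_j)^2$, which gives
\begin{equation}\label{eq:eps}
\eps_j\le\min\{7/8,\ 0.9^{2^j}\}.
\end{equation}
Let $J$ be the least $j\ge7$ with $D_j\ge n$. Then $2^J=O(\log n)$ and $J=O(\ell)$. Only levels $j\le J+1$ occur.

\subsection{Hashing}

\begin{lemma}\label{lem:hash}
For $b=O(\log n)$ there is a random function $h$ from $O(\log n)$-bit names to $\{0,1\}^b$, with seed length $O(b+\ell)$ and computable in $O(\log n)$ space, with the following property. For every set $X$ of at most $2^b$ names there is an event of probability at least $1-2^{-b}$, conditioned on which the values of $h$ on $X$ are uniform and $6$-wise independent.
\end{lemma}
\begin{proof}
Use a field of size $2^{3b+\ell+O(1)}$. Read the bits of a name as the coefficients of a polynomial, and evaluate it at a random point. With probability at least $1-2^{-b}$, these fingerprints are distinct on $X$. Apply an independent random polynomial of degree at most five to the fingerprint and keep $b$ bits.
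\end{proof}

On a subgraph of $G$ with ports in $[\Delta]$, where $\Delta$ is a power of two, we take $b=5\log\Delta$. A \emph{random vertex label} is a prefix of the hash of the vertex. An \emph{edge coin} compares the XOR of the hashes of the two arcs of the edge with a threshold. Its bias can be any multiple of $\Delta^{-5}$.

For an edge $e$, let $X$ consist of the endpoints and arcs of all edges meeting $e$. We call the hash \emph{sound for $e$} if the event of Lemma~\ref{lem:hash} holds. Given soundness, the labels of these vertices are $6$-wise independent and the coins of these edges are $3$-wise independent.

\subsection{Expanders and Small-Bias Sets}\label{sec:exp}

We use two standard constructions.

\begin{lemma}[Expanders of every size; see \cite{RVW02,MRSV21}]\label{lem:exp}
For every $0<\eta\le1/2$ there is $d=d(\eta)\le\eta^{-O(1)}$ such that, for every $N\ge1$, there is a $d$-regular undirected multigraph on $[N]$ whose walk matrix is within $\eta$ of the uniform averaging matrix in spectral norm. Given a vertex and a port, the neighbor and the reverse port are computable in $O(\log(N/\eta))$ space.
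\end{lemma}

The degree is independent of $N$ because one can take a power of a constant-degree family. We fix $\kappa$ so that $d(\eta_j)^3\le D_j$ for all $j$.

\begin{lemma}[Small-bias sets \cite{AGHP92}]\label{lem:bias}
For $s\ge1$ and $0<\xi\le1/2$ there are a power of two $Q$ with $1/\xi\le Q\le O((s/\xi)^2)$ and a map $g:[Q]\to\{0,1\}^s$ such that every nontrivial character of $\{0,1\}^s$ has average at most $\xi$ in absolute value over $g(1),\dots,g(Q)$. Each bit of $g(y)$ is computable in $O(\log(s/\xi))$ space.
\end{lemma}

By Parseval's identity, every $\varphi:\{0,1\}^s\to\{0,1\}$ then satisfies
\begin{equation}\label{eq:sampler}
\E_\sigma\Big(\frac1Q\sum_{y\in[Q]}\varphi(\sigma\oplus g(y))-\E\varphi\Big)^2\le\xi^2
\end{equation}
for uniform $\sigma\in\{0,1\}^s$.

\section{The Fractional Chain}\label{sec:frac}

This section constructs almost maximal fractional solutions deterministically. Each variable has three constraints. In the application, two of them belong to the endpoints of an edge and the third caps its value. All space bounds are proved in Section~\ref{sec:impl}.

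\subsection{Packing Systems}

\begin{definition}[Level-$j$ system]
A level-$j$ system consists of rows and columns. Every column $f$ is incident to an ordered triple of distinct rows, and we write $u\in f$ for incidence. The columns at each row have distinct ports in $[D_j]$. Each incidence has a coefficient $a_{uf}\in(0,1]$ that is a multiple of $D_j^{-2}$, and $\max_{u\in f}a_{uf}=1$ for every $f$.

A solution assigns to each column a nonnegative multiple $x_f$ of $D_j^{-2}$, such that every row has slack
\[
\rho_u=1-\sum_{f\ni u}a_{uf}x_f\ge0 .
\]
Its potential is $\Phi(x)=\sum_f\prod_{u\in f}\rho_u$.
\end{definition}

Every solution satisfies $x_f\le1$.

\begin{lemma}[Fractional guarantee]\label{lem:pack}
On a level-$j$ system with $m$ columns, the procedure $\Pack_j$ defined below returns a solution with $\Phi\le\eps_jm$.
\end{lemma}

\subsection{A Single Lifted Step}

Assume Lemma~\ref{lem:pack} at level $j$. Write $D=D_j$, $\eta=\eta_j$, $\eps=\eps_j$, and $d=d(\eta)$. Let $x$ be a solution of a level-$(j+1)$ system with $m$ columns. Its slacks are multiples of $D^{-8}$, so
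\[
m_f=D^{24}\prod_{u\in f}\rho_u
\]
is an integer. The step divides the slack of each row equally among a cloud of new rows.

\begin{definition}[Lifted step]\label{def:lift}
The lifted rows are the triples $(f,i,k)$ with $i\in[m_f]$ and $k\in[3]$. Such a triple belongs to the cloud of the $k$-th row of $f$. The cloud of $u$ has $N_u=\sum_{f\ni u}m_f$ elements, ordered by the port of $f$ at $u$ and then by $i$. Put the expander of Lemma~\ref{lem:exp}, with error $\eta$, on every nonempty cloud.

The lifted columns above $f$ are the tuples $(f,i,p_1,p_2,p_3)$ with $i\in[m_f]$ and $p_k\in[d]$. The $k$-th row of this column is the $p_k$-th expander neighbor of $(f,i,k)$. For $m_f>0$ set
\[
t_f=\min_{u\in f}\frac{\rho_u}{N_ua_{uf}},\qquad
b_{uf}=\frac{a_{uf}t_fN_u}{\rho_u}.
\]
A column above $f$ has coefficient $b_{uf}$, rounded up to a multiple of $D^{-2}$, at its row in the cloud of $u$.

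Run $\Pack_j$ on the lifted system to obtain $x'$. For each $f$ with $m_f>0$, add $t_f\sum_{f'\text{ above }f}x'_{f'}$ to $x_f$. Round down to multiples of $D^{-4}$, and call the result $x^+$.
\end{definition}

Each lifted row lies in $d^3\le D$ columns, and $\max_{u\in f}b_{uf}=1$. So the lift is a level-$j$ system.

\begin{lemma}\label{lem:lift}
The vector $x^+$ is a solution, and $\Phi(x^+)\le(\eps+4\eta)\Phi(x)+3m/D^2$.
\end{lemma}
\begin{proof}
Let $\rho'_\alpha$ be the slack of a lifted row $\alpha$ under $x'$. Let $\bar\rho_u$ be the average of these slacks over the cloud of $u$.

\textbf{Feasibility.} Rows with empty clouds are unaffected. For any other row $u$ we have $a_{uf}t_f=(\rho_u/N_u)b_{uf}$. Before the final rounding, the load added to $u$ is therefore $\rho_u$ times the average load in its cloud, measured with the unrounded coefficients $b_{uf}$. So measured, the load of $\alpha$ lies between $1-\rho'_\alpha-1/D$ and $1-\rho'_\alpha$. Hence the new slack of $u$ is $\tau_u\rho_u$, where
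\[
0\le\tau_u\le\min\{1,\ \bar\rho_u+1/D\}.
\]
Rounding down preserves feasibility.

\textbf{Potential.} Put $Z=\sum_fm_f=D^{24}\Phi(x)$. The lift has $3Z$ rows and $d^3Z$ columns. Let $w_\alpha$ be the average of $\rho'$ over the expander neighbors of $\alpha$. Dividing the guarantee of $\Pack_j$ by $d^3$ gives
\[
\sum_{f}\sum_{i\in[m_f]}\prod_{k=1}^3w_{(f,i,k)}\le\eps Z .
\]
Write $u(\alpha)$ for the row whose cloud contains $\alpha$. Expansion gives $\sum_\alpha(w_\alpha-\bar\rho_{u(\alpha)})^2\le3\eta^2Z$. By Cauchy--Schwarz, $\sum_\alpha|w_\alpha-\bar\rho_{u(\alpha)}|\le3\eta Z$.

Numbers in $[0,1]$ satisfy $\prod_k\tau_k\le\prod_kw_k+\sum_k\max\{\tau_k-w_k,0\}$. Thus
\[
\sum_fm_f\prod_{u\in f}\tau_u\le(\eps+3\eta+3/D)Z\le(\eps+4\eta)Z .
\]
The left side is $D^{24}$ times the potential before rounding. Rounding increases each slack by at most $D^2\cdot D^{-4}$, and hence the potential by at most $3m/D^2$.
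\end{proof}

\subsection{Assembling the Fractional Chain}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
The procedure $\Pack_0$ starts at zero and performs $D_0^2$ iterations. Each iteration simultaneously adds $D_0^{-2}$ to every column whose three rows have slack at least $1/D_0$. This preserves feasibility. A column that misses an iteration has a row with slack below $1/D_0$. A column that misses none has value one, and so has a row with slack zero. Hence $\Phi\le m/D_0\le\eps_0m$.

The procedure $\Pack_{j+1}$ starts at zero, where $\Phi=m$, and applies two lifted steps. Since $\eps+4\eta\le1$, Lemma~\ref{lem:lift} gives
\[
\Phi\le\big((\eps+4\eta)^2+6/D^2\big)m\le(\eps^2+20\eta)m=\eps_{j+1}m.\qedhere
\]
\end{proof}

\section{The Rounding Chain}\label{sec:round}

We next sample matchings with nearly optimal edge marginals from a short seed. All graphs in this section are subgraphs of $G$.

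\begin{lemma}[Rounding guarantee]\label{lem:round}
Let $H$ have ports in $[D_j]$. The procedure $\Round_j$ defined below uses $s_j=O(2^j\ell)$ random bits and always returns a matching $M$ of $H$. Every edge $e$ of $H$ satisfies
\[
\Pr[e\in M]\ge(1-\eps_j)/D_j .
\]
\end{lemma}

Throughout the section, $D=D_j$, $\eta=\eta_j$, and $\eps=\eps_j$. Recall that $D\ge\eta^{-8}$.

\subsection{Trimming a Sample}

To \emph{trim} a set of selected edges to degree $D$, simultaneously delete all edges at vertices that have more than $D$ selected edges. Then renumber the remaining ports, in order, within $[D]$. The result is a valid input to $\Round_j$ for every outcome of the selection.

\begin{lemma}\label{lem:trim}
Suppose that each edge $f$ is selected with probability $p_f$. Suppose also that, at each endpoint of $e$, the selections are $3$-wise independent and their probabilities sum to at most $(1-\eta)D$. Then $e$ is selected and survives trimming with probability at least $(1-\eta)p_e$.
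\end{lemma}
\begin{proof}
Condition on selecting $e$. At either endpoint, the number of other selected edges has mean at most $(1-\eta)D$ and variance at most $D$. By Chebyshev's inequality, it reaches $D$ with probability at most $1/(\eta^2D)\le\eta/2$.
\end{proof}

\subsection{Squaring the Loss}

Assume Lemma~\ref{lem:round} at level $j$. We want to apply it a second time to the vertices left over by a first call. For this, the leftover vertices must be spread evenly. We enforce this by quotas on a short list of outcomes of the first call.

Apply Lemma~\ref{lem:bias} with $s=s_j$ and $\xi=\eta^2/D$, and set
\[
q=\lfloor(1-\eps-\eta)Q/D\rfloor,\qquad \beta=1-qD/Q .
\]
Since $D/Q\le\eta$, we have $\eps+\eta\le\beta\le\eps+2\eta<1$. Let $p$ be $(1-\eta)/(\beta D)$ rounded down to a multiple of $D^{-2}$. Then $(1-2\eta)/(\beta D)\le p\le1$.

\begin{definition}[The procedure $\Round_{j+1}$]\label{def:round}
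Given $H$ with ports in $[D^2]$, perform the following steps with independent seeds.
\begin{enumerate}
\item \textbf{Partition.} Give each vertex a random label $\pi(u)\in[D]$. Select an edge if its endpoints have equal labels and its coin of bias $1-\eta$ succeeds. Trim to degree $D$, obtaining $H_1$.
\item \textbf{Quotas.} Choose $\sigma\in\{0,1\}^{s_j}$ uniformly. For each $y\in[Q]$, run $\Round_j$ on $H_1$ with seed $\sigma\oplus g(y)$. Keep each edge only in the first $q$ of these matchings that contain it, and call the results $M^1,\dots,M^Q$. A vertex is covered by at most $qD$ of them. Reserve for each vertex the first $\beta Q$ indices at which it is uncovered.
\item \textbf{First matching.} Choose uniform $4$-wise independent indices $y_1,\dots,y_D\in[Q]$. Let $M_1$ contain, for each $a\in[D]$, the edges of $M^{y_a}$ whose endpoints have label $a$. Let $U$ be the set of vertices $u$ for which $y_{\pi(u)}$ is reserved.
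\item \textbf{Second matching.} Select each edge of $H[U]$ by a new coin of bias $p$, using the arc names of $H$. Trim to degree $D$, obtaining $H_2$. Let $M_2$ be the result of $\Round_j$ on $H_2$.
\end{enumerate}
Return $M_1\cup M_2$.
\end{definition}

The set $M_1$ is a union of matchings on disjoint vertex sets, and it covers no vertex of $U$. So the output is a matching. The quotas also give the following exact property.
\begin{quote}
$(*)$ Conditioned on any outcome of Steps 1 and 2, any four or fewer vertices with distinct labels lie in $U$ independently, each with probability $\beta$.
\end{quote}

\begin{lemma}\label{lem:square}
Every edge $e=uv$ of $H$ lies in $M_1\cup M_2$ with probability at least $(1-\eps^2-8\eta)/D^2$.
\end{lemma}
\begin{proof}
The three hash functions in Steps 1 and 4 are all sound for $e$ with probability at least $1-\eta$. We condition on this until the last paragraph. The separate seeds remain independent.

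\textbf{The first matching.} Since $H$ is simple, the selections in Step 1 are $3$-wise independent at each endpoint of $e$. Each has probability $(1-\eta)/D$. Lemma~\ref{lem:trim} gives $\Pr[e\in H_1]\ge(1-\eta)^2/D$.

Fix such an $H_1$. A uniform seed puts $e$ in the output of $\Round_j$ with probability at least $(1-\eps)/D$. By~\eqref{eq:sampler} and Chebyshev's inequality, the fraction of the $Q$ runs containing $e$ is at least $(1-\eps-\eta)/D$, except with probability $\eta^2$. In that case $e$ lies in exactly $q$ of the $M^y$. As $q/Q=(1-\beta)/D$,
\begin{equation}\label{eq:first}
\Pr[e\in M_1]\ge(1-3\eta)(1-\beta)/D^2 .
\end{equation}

\textbf{The second matching.} Let $\mathcal E$ be the event that $\pi(u)\ne\pi(v)$, that $u,v\in U$, and that the coin of $e$ in Step 4 succeeds. By $(*)$, $\Pr[\mathcal E]=(1-1/D)\beta^2p$. Also by $(*)$, conditioning on $\mathcal E$ has the same effect on $\pi$ as conditioning only on $\pi(u)\ne\pi(v)$.

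Let $w,w'$ be distinct neighbors of $u$ other than $v$. Given $\mathcal E$, the label of $w$ equals that of $u$ or $v$ with probability $2/D$. The four labels fail to be distinct with probability at most $5/D$. Therefore
\[
\beta(1-2/D)\le\Pr[w\in U\mid\mathcal E]\le\beta+2/D,\qquad
\Pr[w,w'\in U\mid\mathcal E]\le\beta^2+5/D .
\]
The coins of $e$, $uw$, and $uw'$ are independent of each other and of $U$. So, given $\mathcal E$, the indicators of selecting $uw$ and $uw'$ have covariance at most $9p^2/D$.

Let $Y$ count the selected edges at $u$ other than $e$. Using $\beta\ge\eta$, we get
\[
\E[Y\mid\mathcal E]\le(1-\eta)D+2/\beta\le(1-\eta/2)D,\qquad
\operatorname{Var}[Y\mid\mathcal E]\le D+9D^3p^2\le10D/\eta^2 .
\]
Thus $\Pr[Y\ge D\mid\mathcal E]\le40/(\eta^4D)\le\eta$. The same bound holds at $v$. The last call to $\Round_j$ has a fresh seed, so
\begin{equation}\label{eq:second}
\Pr[e\in M_2]\ge\Big(1-\frac1D\Big)\beta^2p\,(1-2\eta)\,\frac{1-\eps}{D}
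\ge(1-5\eta)\frac{\beta(1-\eps)}{D^2}.
\end{equation}

\textbf{The sum.} The events in \eqref{eq:first} and \eqref{eq:second} are disjoint. Removing the conditioning on soundness leaves probability at least $(1-6\eta)(1-\beta\eps)/D^2$. Finally, $\beta\eps\le\eps^2+2\eta$.
\end{proof}

\subsection{Assembling the Rounding Chain}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
The procedure $\Round_0$ marks each edge by a coin of bias $1/(4D_0)$ and keeps the marked edges that meet no other marked edge. Each edge is kept with probability at least
\[
(1-D_0^{-5})\,\frac1{4D_0}\Big(1-\frac{2D_0-2}{4D_0}\Big)\ge\frac1{8D_0}.
\]
Lemma~\ref{lem:square} is the induction step.

The seed lengths satisfy $s_0=O(\ell)$ and $s_{j+1}=2s_j+O(2^j+\ell+\log s_j)$. A crude induction gives $s_j\le2^{O(j+1)}\ell$, so the term $\log s_j$ is absorbed by the others. Hence $s_j=O(2^j(j+\ell))=O(2^j\ell)$.
\end{proof}

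\section{The Degree-Reduction Step}\label{sec:reduce}

We now combine the two chains. For $j\ge7$, a vertex of a graph is \emph{$j$-heavy} if its degree exceeds $D_{j-1}$. It is \emph{$6$-heavy} if its degree is positive. Let $h_j(H)$ be the number of $j$-heavy vertices of $H$, and put $\theta_j=2^{-2^j}$.

\begin{lemma}[Degree reduction]\label{lem:reduce}
Let $6\le j\le J$, and let $H\subseteq G$ have ports in $[D_j]$. There is a procedure $\Reduce_j$ that uses $O(2^j\ell)$ random bits and returns a matching $M$ of $H$ such that $|M|\le h_j(H)$ always holds and
\[
\E\,h_j\big(H-V(M)\big)\le\tfrac12\theta_j\,h_j(H).
\]
\end{lemma}
\begin{proof}
Call an edge \emph{active} if it has a $j$-heavy endpoint. Let $m$ be the number of active edges. We describe one iteration, first for $j\ge7$. Write $D=D_{j-2}$ and $\eta=\eta_{j-2}$.

\textbf{A fractional matching.} Create one column for each of the $2m$ active arcs. It has coefficient $1/(2D)$ in the rows of its two endpoints and coefficient one in a private row. Since $2D_j\le D_{j+1}$, this is a level-$(j+1)$ system. Let $x$ be the output of $\Pack_{j+1}$. For an active edge $e=uv$, put $z_e=(x_{uv}+x_{vu})/(2D)$. Then
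\[
z_e\le1/D,\qquad \sum_{e\ni u}z_e=1-\rho_u .
\]

Call $e$ \emph{full} if $z_e\ge1/(4D)$. Each vertex meets at most $4D$ full edges, and there are at most $2m/D^2$ heavy vertices. So at most $8m/D$ edges are full. For every other active edge, both private rows have slack at least $1/2$. The sum of $\rho_u\rho_v$ over those edges is therefore at most $\Phi(x)\le2\eps_{j+1}m$. By Cauchy--Schwarz,
\begin{equation}\label{eq:minslack}
\sum_{uv\text{ active, not full}}\min\{\rho_u,\rho_v\}\le m\sqrt{2\eps_{j+1}} .
\end{equation}

\textbf{Rounding.} Select each active edge by a coin of bias $(1-\eta)Dz_e$, which is a multiple of $D_j^{-5}$. Trim to degree $D$ and apply $\Round_{j-2}$. By Lemmas~\ref{lem:hash}, \ref{lem:trim}, and~\ref{lem:round}, the edge $e$ is matched with probability at least $(1-\eta)^3(1-\eps_{j-2})z_e$. These events are disjoint for edges at a common vertex. Hence $u$ stays uncovered with probability at most $\rho_u+\eps_{j-2}+3\eta$.

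By \eqref{eq:minslack} and \eqref{eq:eps}, the expected number of active edges with both endpoints uncovered is at most
\[
\Big(\frac8D+\sqrt{2\eps_{j+1}}+\eps_{j-2}+3\eta\Big)m
\le4\cdot0.9^{2^{j-2}}m\le2^{-2^{j-6}}m .
\]
The last inequality uses $0.9^8<1/2$ and $j\ge7$.

For $j=6$, an iteration simply applies $\Round_6$. It multiplies the expected number of edges by at most the constant $1-1/(8D_6)$.

\textbf{Repetition.} Delete the covered vertices and repeat with a fresh seed. Deletions create no heavy vertices and no active edges. We have $m\le D_jh_j(H)$ at the start. At every stage, the number of heavy vertices is at most twice the number of active edges. Since $\log(D_j/\theta_j)=O(2^j)$, a constant number of iterations gives the stated expectation. Every matched edge has an endpoint that is heavy in $H$, so $|M|\le h_j(H)$.
\end{proof}

\section{The Two-Dimensional Matching Chain}\label{sec:chain}

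Removing all $j$-heavy vertices takes $O(2^{-j}\log n)$ applications of $\Reduce_j$. Finishing the levels one after another would therefore cost $O(\ell\log n)$ bits for each of $O(\ell)$ levels. Following~\cite{Yan26}, we start each level on a provisional input and let it repair its matching when that input changes.

\subsection{The Update Rule}

For a level $6\le j\le J$ and a round $r\ge0$ we define five objects:
\begin{itemize}
\item an input set $A^{j,r}\subseteq V$;
\item a matching $M^{j,r}$ of $G[A^{j,r}]$;
\item the free set $F^{j,r}=A^{j,r}\setminus V(M^{j,r})$;
\item the set $B^{j,r}$ of $j$-heavy vertices of $G[F^{j,r}]$;
\item the trimmed output $P^{j,r}=F^{j,r}\setminus B^{j,r}$.
\end{itemize}

\begin{definition}[The chain]\label{def:chain}
All five objects are empty in round zero. For $r\ge1$, put
\[
A^{J,r}=V,\qquad A^{j,r}=P^{j+1,\lfloor(r-1)/2\rfloor}\quad(j<J).
\]
Let $\overline M$ consist of the edges of $M^{j,r-1}$ with both endpoints in $A^{j,r}$. Let $\overline F=A^{j,r}\setminus V(\overline M)$, and set
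\[
M^{j,r}=\overline M\cup\Reduce_j\big(G[\overline F]\big).
\]
The global seed is a sequence of blocks of $O(\ell)$ bits each. This call to $\Reduce_j$ reads the blocks with indices in the window $((r-1)2^j,\ r2^j]$.
\end{definition}

Because outputs are trimmed, $G[A^{j,r}]$ has maximum degree at most $D_j$ for every seed. For $j<J$, we number its ports in increasing order of the neighbors.

Different levels read the same blocks. However, by induction, the objects at $(j,r)$ depend only on the first $r2^j$ blocks. Since $\lfloor(r-1)/2\rfloor2^{j+1}\le(r-1)2^j$, the input of each call to $\Reduce_j$ is independent of that call's window. The analysis needs no other independence.

\subsection{Stabilization}

For $r\ge1$, define the numbers of input and output changes by
\[
c(j,r)=|A^{j,r}\sd A^{j,r-1}|,\qquad c'(j,r)=|P^{j,r}\sd P^{j,r-1}| .
\]
Put $K_J=n/\theta_J$ and $K_{j-1}=30D_jK_j/\theta_{j-1}$. Then
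\[
\log K_j\le\log n+\sum_{i\le J}O(2^i)=O(\log n).
\]

\begin{lemma}[Decay of changes]\label{lem:decay}
For all levels $j$ and all $r\ge1$,
\[
\E\,c(j,r)\le K_j\theta_j^r,\qquad
\E|B^{j,r}|\le4D_jK_j\theta_j^{r+1},\qquad
\E\,c'(j,r)\le30D_jK_j\theta_j^r .
\]
\end{lemma}
\begin{proof}
We use downward induction on $j$. The first bound holds at level $J$, where $c(J,1)=n$ and all later input changes vanish. Assume the first bound at level $j$.

\textbf{Heavy vertices.} A vertex of $\overline F\sd F^{j,r-1}$ has entered the input, has left it, or was matched to a vertex that left. Thus $|\overline F\sd F^{j,r-1}|\le2c(j,r)$.

Let $\bar h=h_j(G[\overline F])$. A heavy vertex of $G[\overline F]$ outside $B^{j,r-1}$ belongs to $\overline F\setminus F^{j,r-1}$ or has a neighbor in that set. As degrees in $G[\overline F]$ are at most $D_j$,
\[
\bar h\le|B^{j,r-1}|+4D_j\,c(j,r).
\]
Lemma~\ref{lem:reduce}, applied conditionally on the earlier blocks, gives $\E|B^{j,r}|\le\frac12\theta_j\E\bar h$. Starting from $B^{j,0}=\varnothing$, induction on $r$ yields $\E\bar h\le8D_jK_j\theta_j^r$ and the second bound.

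\textbf{Output changes.} The call to $\Reduce_j$ covers at most $2\bar h$ vertices, and $|B^{j,r}|\le\bar h$. Therefore
\[
c'(j,r)\le|F^{j,r}\sd F^{j,r-1}|+|B^{j,r}|+|B^{j,r-1}|
\le2c(j,r)+3\bar h+|B^{j,r-1}| .
\]
Taking expectations proves the third bound.

\textbf{The next level.} For $r\ge1$ we have $c(j-1,2r+1)=c'(j,r)$, and all other input changes at level $j-1$ vanish. Since $\theta_j=\theta_{j-1}^2$, the definition of $K_{j-1}$ gives the first bound at level $j-1$.
\end{proof}

\begin{lemma}[The final matching]\label{lem:final}
Let $T=C\,2^J$ for a sufficiently large integer constant $C$, and let $r_j=T/2^j$. For some seed of $T$ blocks, $\bigcup_{j=6}^JM^{j,r_j}$ is a maximal matching of $G$.
\end{lemma}
\begin{proof}
We have $\theta_j^{r_j}=2^{-T}$ and $\log n=O(2^J)$. For large $C$, Lemma~\ref{lem:decay} gives
\[
\E\sum_j\big(|B^{j,r_j}|+c'(j,r_j)\big)\le2^{-T}\sum_j34D_jK_j<1 .
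\]
Choose a seed for which all these counts are zero. For $j>6$,
\[
A^{j-1,r_{j-1}}=P^{j,r_j-1}=P^{j,r_j}=F^{j,r_j}.
\]
So each level works on exactly the vertices left uncovered by the levels above it, and the union is a matching. Its uncovered set is $F^{6,r_6}$. This set spans no edge because $B^{6,r_6}$ is empty.
\end{proof}

\section{Evaluation in Small Space}\label{sec:impl}

None of the intermediate graphs or solutions is stored. We recompute each value when it is needed. The bounds in this section hold for every seed.

\subsection{Shared Registers and Local Operations}

Besides the recursion stack, the algorithm has three shared areas.
\begin{itemize}
\item The \emph{seed register} has $O(T\ell)$ bits.
\item The \emph{address register} holds a vertex of $G$ followed by a list of labels. The labels identify a row or column of a packing system. There are $O(2^i)$ label bits for each level $i\le J+1$, so the total length is $O(\log n)$.
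\item A \emph{scratch area} of $O(\log n)$ bits is used for reading the input, arithmetic, hashing, and the maps of Section~\ref{sec:exp}. Nothing in it is needed across a recursive call.
\end{itemize}
Unfolding the definitions gives $\log^{O(1)}n$ procedure instances. Here the $Q$ runs in Step 2 of Definition~\ref{def:round} count as one instance. Each frame records its instance in $O(\ell)$ bits, which determines its level, its inputs, and its segment of the seed.

A graph is accessed by \emph{moves}. A move takes a port and either reports that it is unused, or changes the address to the neighbor and returns the reverse port. Values on vertices and edges are accessed by \emph{queries}, which restore the address before returning. Both kinds of call restore the seed register. A packing system is accessed through its incidence graph.

A construction has \emph{overhead} $c$ if, whenever its inputs are accessible with $S$ bits of stack, its outputs are accessible with $S+c$ bits. Overheads add under composition. Successive calls from one frame reuse the same stack space.

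\begin{lemma}[Local operations]\label{lem:local}
On a graph with ports in $[\Delta]$, each of the following has overhead $O(\log\Delta+\ell)$:
\begin{itemize}
\item summing $O(\log\Delta)$-bit integers over the edges or neighbors of a vertex;
\item evaluating random vertex labels and edge coins;
\item passing to a subgraph given by queries, renumbering its ports, and translating between the two numberings;
\item trimming.
\end{itemize}
\end{lemma}
\begin{proof}
To inspect a neighbor, move to it, keep the reverse port in the frame, make the query, and move back. A sum also needs a port counter and an accumulator. An edge coin keeps one $O(\log\Delta)$-bit hash value while it visits the other endpoint. The new number of a port is its rank among the retained ports, so both translations are done by counting. Trimming combines a constant number of these operations.
\end{proof}

\subsection{Stack Bounds}

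\begin{lemma}\label{lem:overhead}
The procedures $\Pack_j$, $\Round_j$, and $\Reduce_j$ have overhead $O(2^j\ell)$.
\end{lemma}
\begin{proof}
Both $\Pack_0$ and $\Round_0$ consist of a constant number of local operations. We show that the overheads in both chains satisfy
\begin{equation}\label{eq:overhead}
c_{j+1}\le2c_j+O(2^j+\ell).
\end{equation}
This gives $c_j=O(2^j(j+\ell))=O(2^j\ell)$.

\textbf{The fractional chain.} In Definition~\ref{def:lift}, the address of a lifted row or column is the address of $f$ followed by one $O(2^j)$-bit label. An operation on the lift first transfers this label to its frame and then works in the underlying system.

The numbers $\rho_u$, $m_f$, $N_u$, $t_f$, and $b_{uf}$ are rationals of $O(2^j)$ bits. They are obtained from $x$ by a constant number of local operations. To follow an expander edge from $(f,i,k)$, move to the $k$-th row $u$ of $f$. Find the position of $(f,i,k)$ in the cloud by summing multiplicities over the smaller ports. Compute the neighboring position and the reverse expander port. A second scan converts this position into a triple $(f',i',k')$, and we move to $f'$.

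A port of a lifted row consists of an expander port and the two remaining indices among $p_1,p_2,p_3$. The routine above therefore gives moves in both directions, with their reverse ports. So the lift has overhead $O(2^j+\ell)$.

To obtain $x_f^+$, loop over the labels of the columns above $f$ and add their values. One lifted step thus has overhead $c_j+O(2^j+\ell)$, and two steps give~\eqref{eq:overhead}.

\textbf{The rounding chain.} The graph $H_1$ is obtained from $H$ by local operations. An index $y\in[Q]$ has $O(2^j+\ell)$ bits. To query the $y$-th run, XOR $g(y)$ in place into the segment holding $\sigma$, call $\Round_j$, and undo the XOR. This is valid because access to $H_1$ never reads that segment. The frame keeps $y$ and no copy of the seed.

Membership in $M^y$ is decided by counting earlier runs that contain the edge. Reserved indices are found by counting earlier indices at which the vertex is uncovered. A constant number of nested counters therefore gives $M_1$ and $U$ with overhead $c_j+O(2^j+\ell)$. Local operations give $H_2$, and the second call adds $c_j$. After translating ports back to $H$, we obtain~\eqref{eq:overhead}.

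\textbf{Degree reduction.} An arc and its private row are addressed by the tail, the port, and a flag. So $\Reduce_j$ composes a constant number of local operations and of calls to $\Pack$ and $\Round$ at levels at most $j+1$.
\end{proof}

\begin{lemma}\label{lem:stack}
All objects at position $(j,r)$ of the chain are accessible with $O(\log n+r2^j\ell)$ bits of stack.
\end{lemma}
\begin{proof}
We provide membership queries for the four vertex sets, moves in $G[A^{j,r}]$, and an operation $\mathsf{Mate}^{j,r}$. This operation moves the address to its partner in $M^{j,r}$ or reports that there is none. A second application undoes the first. Port numbers from different rounds therefore never have to be compared.

Let $S(j,r)$ bound the stack use of these operations. Round zero is trivial. In $G$, port $v$ of $u$ leads to $v$ and has reverse port $u$, so access to $G$ takes $O(\log n)$ bits.

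For $j<J$, put $r'=\lfloor(r-1)/2\rfloor$. The graph $G[A^{j,r}]$ is the subgraph of $G[A^{j+1,r'}]$ induced by $P^{j+1,r'}$, so Lemma~\ref{lem:local} applies. To test whether a vertex is covered by $\overline M$, use $\mathsf{Mate}^{j,r-1}$ and test both endpoints for membership in $A^{j,r}$. This gives access to $G[\overline F]$.

The operation $\mathsf{Mate}^{j,r}$ follows the retained edge if there is one. Otherwise it scans the ports for an edge chosen by $\Reduce_j$. Local operations then give $F^{j,r}$, $B^{j,r}$, and $P^{j,r}$. By Lemma~\ref{lem:overhead},
\[
S(j,r)\le\max\{S(j,r-1),\,S(j+1,r')\}+O(2^j\ell),
\]
where the second term of the maximum is $O(\log n)$ for $j=J$. Since $r'2^{j+1}\le(r-1)2^j$, the claim follows by induction on $r2^j$.
\end{proof}

\section{Proofs of the Main Results}

\subsection{Maximal Matching}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $T=O(\log n)$ from Lemma~\ref{lem:final}, and enumerate all seeds of $O(T\ell)$ bits. For a given seed, Lemma~\ref{lem:stack} lets us decide whether a pair of vertices belongs to $\bigcup_jM^{j,r_j}$ in $O(T\ell)$ space. With $O(\log n)$ further bits, we check whether this union is a maximal matching. By Lemma~\ref{lem:final}, some seed passes. We output the matching of the first such seed. The total space is $O(T\ell)=O(\log n\log\log n)$.
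\end{proof}

\subsection{Vertex Cover and Maximum Matching}

The reduction below uses the layering of McGregor~\cite{McG05} and a simultaneous depth-first search as in~\cite{EKMS12}. We include it to show that it is deterministic and preserves the space bound.

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
The endpoints of a maximal matching form a $2$-approximate vertex cover.

Let $\mu$ be the maximum matching size, let $k=\lceil2/\delta\rceil$, and let $M$ be a matching with $|M|<(1-\delta)\mu$. We show how to add $\Omega_\delta(\mu)$ to its size.

\textbf{Layering.} There are more than $\delta\mu$ vertex-disjoint augmenting paths, and at least $\delta\mu/2$ of them have at most $k$ edges of $M$. Color the vertices by a $(2k+2)$-wise independent hash with $O(k)$ colors and an $O_\delta(\log n)$-bit seed. By averaging, there are a seed and an even $a\le2k+2$ for which at least $\gamma\mu$ of these paths are colored $1,\dots,a$ in order. Here $\gamma>0$ depends only on $\delta$.

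Layer $i$ consists of the vertices of color $i$ that are uncovered if $i\in\{1,a\}$ and covered otherwise. Direct the edges outside $M$ from each odd layer to the next layer, and the edges of $M$ from each even layer to the next. Discard all other edges. Every path from the first layer to the last is augmenting.

\textbf{Search.} Start an active path at every first-layer vertex, and mark these vertices visited. In each round, find a maximal matching between the heads of active paths and their unvisited out-neighbors. A matched head advances to its partner, which becomes visited. An unmatched head is deleted from its path. A path disappears when it is empty and is finished when it reaches the last layer.

There are at most $3\mu$ advances in total, because at most $2\mu$ enter covered vertices and at most $\mu$ finish a path. A path still active after $R$ rounds has advanced at least $R/2$ times. So at most $6\mu/R$ paths are then active.

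A deleted vertex has no unvisited out-neighbor, and no last-layer vertex is deleted. Hence every path from the first layer to the last meets an active or finished path. There are therefore at least $\gamma\mu/a$ active or finished paths. For a sufficiently large constant $R$, at least $\gamma\mu/(2a)$ are finished, and we augment along them.

\textbf{Space.} Try all seeds and all $a$, and keep the first choice with the largest gain. Starting from the empty matching, $O_\delta(1)$ such improvements reach size $(1-\delta)\mu$. The computation nests a constant number of maps with polynomial-size outputs. By Theorem~\ref{thm:main}, each uses $O(\log n\log\log n)$ space, and so does their composition.
\end{proof}

\end{document}
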